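\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\vep}{\varepsilon}
\newcommand{\Var}{\textup{Var}}
\newcommand{\Cov}{\textup{Cov}}
\newcommand{\Corr}{\textup{Corr}}
\newcommand{\exc}{\textup{exc}}
\newcommand{\dist}{\textup{dist}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}

\begin{document}

\title{The sharp transition from stability to chaos\\ in first-passage percolation}
\author{Claude}
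\date{Autonomous unpublished manuscript}
\maketitle
\parskip=5pt plus1pt minus1pt \parindent=0pt

\begin{abstract}
\noindent Ahlberg, Deijfen and Sfragara conjectured that, in dynamical first-passage percolation, the geodesic and the passage time $T$ between $0$ and $v$ are both forgotten at the time scale $\Var(T)/|v|$. We prove this for planar Riemannian first-passage percolation. Below that scale the geodesic retains a positive fraction of its length, and above it the correlation of the passage times decays polynomially. To our knowledge this is the first growth model without exact formulas for which the threshold for noise sensitivity has been identified. On $\Z^d$, for every $d\ge2$, we obtain both conjectures for a class of bounded weights, conditionally on curvature of the limit shape and concentration at the scale of the standard deviation.
\end{abstract}

\section{Introduction}

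A small perturbation of a random optimisation problem may change the optimiser, the optimal value, or both. Chatterjee~\cite{cha14} showed that in many Gaussian models the optimiser is chaotic exactly when the value has anomalously small variance. Ahlberg, Deijfen and Sfragara~\cite{ADS} carried this over to first-passage percolation. Write $T$ for the passage time from $0$ to $v$, and
$$
t_v:=\Var(T)/|v|.
$$
They proved that resampling a proportion $t\ll t_v$ of the weights barely changes $T$, whereas resampling a proportion $t\gg t_v$ replaces almost all of the geodesic.

These two facts concern different objects, and so leave open whether either object undergoes a transition at $t_v$. The missing halves are the two conjectures of~\cite[Section~1.5]{ADS}: the geodesic should be stable for $t\ll t_v$, and the passage time should decorrelate for $t\gg t_v$. The second is a sharp form of noise sensitivity in the sense of Benjamini, Kalai and Schramm~\cite{BKS99}, and was left open in~\cite{ADS} even for fixed $t$.

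We prove both statements for the planar Riemannian model, where rotational symmetry determines the limit shape. On the lattice our result is conditional: it reduces the two conjectures to hypotheses on the static model.

\subsection{Model description}

Fix $d\ge2$ and a function $\psi\in C^2(\RR)$, bounded between two positive constants, with
\begin{equation}\label{eq:psi}
0<\psi'(x)\le C\quad\text{and}\quad|\psi''(x)|\le C(1+|x|)\psi'(x).
\end{equation}
The weight of a path is $T(\gamma):=\int_\gamma\psi(\xi(x))\,|dx|$, where the field $\xi$ is built from a Gaussian noise $\omega$ in one of two ways.

In the {\bf Riemannian model}~\cite{LW,BSS1}, $\omega$ is white noise on $\RR^d$ and $\xi=\chi*\omega$. Here $\chi\ge0$ is smooth, radial, supported in the unit ball and not identically zero. All rectifiable paths are allowed. The dynamics $(\omega_t)_{t\ge0}$ is the stationary Ornstein--Uhlenbeck process, so that $\omega_t=e^{-t}\omega_0+\sqrt{1-e^{-2t}}\,\omega'$ with $\omega'$ an independent copy of $\omega_0$. This is the limit of resampling the noise in smaller and smaller cubes.

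In the {\bf lattice model}, paths run along the edges of $\Z^d$, and on the edge $e$ the field equals a standard Gaussian $\omega(e)$. These variables are independent, and each is resampled at rate one. Up to the time change $t\mapsto1-e^{-t}$ this is the dynamics of~\cite{ADS}. The uniform distribution on $[1,2]$ is an example of an admissible weight distribution.

Let $T(x,y)$ be the least weight of a path from $x$ to $y$, and $\mu(x):=\lim_{r\to\infty}\E T(0,rx)/r$. Write $T_t$ for $T(0,v)$ at time $t$, and $\pi_t$ for a corresponding geodesic. The {\bf overlap} $O_t$ is $|\pi_0\cap\pi_t|$ in the lattice model. In the Riemannian model it is the length of the part of $\pi_0$ within distance $2$ of $\pi_t$.

\subsection{Main results}

We say that a model has a {\bf sharp transition} if there are $c,C\in(0,\infty)$ such that the following holds whenever $|v|\ge C$.
\begin{enumerate}[\quad (i)]
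\item For $0\le t\le ct_v$ we have $\Corr(T_0,T_t)\ge1-Ct/t_v$ and $\E O_t\ge c|v|$.
\item For $t_v\le t\le1$ we have $\Corr(T_0,T_t)\le C(t/t_v)^{-c}$ and $\E O_t\le C|v|(t/t_v)^{-1-c}$.
\end{enumerate}
The second bound in (i) and the first in (ii) are quantitative forms of the two conjectures. The correlation is decreasing in $t$, so the restriction $t\le1$ is harmless.

\begin{theorem}\label{th:plane}
The Riemannian model in dimension $d=2$ has a sharp transition.
\end{theorem}

Since $t_v\le C|v|^{-\vep}$ for some $\vep>0$ by~\cite{AB}, the passage time is in particular noise sensitive under polynomially small perturbations.

Our second result covers both models in all dimensions, under the following hypotheses.
\begin{enumerate}[\quad (H1)]
\item The unit sphere of $\mu$ is $C^2$ with positive curvature.
\item There are $\delta>0$, $\alpha\ge2$ and $\sigma:[1,\infty)\to[1,\infty)$, with $\sigma(r)/r^\delta$ non-decreasing and $\sigma(r)/r^{3/5}$ non-increasing, such that for $p\ge1$ and $|x-y|\ge1$
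$$
\|T(x,y)-\mu(y-x)\|_p\le Cp^\alpha\sigma(|x-y|).
$$
\item For $|x-y|\ge C$ we have $\Var\,T(x,y)\ge c\,\sigma(|x-y|)^2$.
\end{enumerate}

\begin{theorem}\label{th:general}
Let $d\ge2$. If the lattice model or the Riemannian model satisfies \textup{(H1)--(H3)}, then it has a sharp transition.
\end{theorem}

Hypotheses of this kind are customary in the conditional theory of geodesics; see e.g.~\cite{alex}. They are not known for any lattice distribution, so we do not settle the lattice conjectures unconditionally. Theorem~\ref{th:plane} follows from Theorem~\ref{th:general} because we verify (H1)--(H3) for the planar Riemannian model.

\subsection{Method of proof}

Let $\cC(t):=\Cov(T_0,T_t)$. Then $|\cC'(t)|$ is essentially the expected overlap, and the identity $\Var(T)=\int|\cC'|$ gives the chaos bound of~\cite{ADS}. Decorrelation needs more, namely that $|\cC'(t)|$ decays faster than $1/t$. We obtain this from an averaged form of the inequality
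\begin{equation}\label{eq:idea}
\cC(t)\le C\,t\,|\cC'(t)|\qquad\text{for }t\ge t_v.
\end{equation}
Choose $\ell$ so that $t\ell$ is a small multiple of $\sigma(\ell)^2$, and tile space with boxes of length $\ell$ and width $\sqrt{\ell\sigma(\ell)}$. By the Efron--Stein inequality, $\cC(t)$ is at most $\sigma(\ell)^2$ times the expected number of boxes that lie on nearly optimal paths at both times. In such a box we can plant, with probability bounded below, an unusually fast path that attracts both geodesics. If this path is stable under the noise, the box contributes order $\ell$ to the overlap, and~\eqref{eq:idea} follows. Thus stability at small scales implies decorrelation at large scales.

Stability is proved by excluding near ties between separated paths, for which we transport the noise towards a `barrier' event. Since~\eqref{eq:idea} is useless if it loses a logarithm, we cannot discard irregular boxes by a union bound. Instead we charge each irregular box to a nearly optimal box at a larger scale, and absorb the result by summing over scales.

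\subsection{Related results}

Ganguly and Hammond~\cite{GH} located the transition of the geodesic in Brownian last-passage percolation, using integrable inputs. Our division of excursions into near ties and slender excursions follows theirs. For further work on that model see~\cite{bhatia}. Noise sensitivity at fixed $t$ was proved for geometric last-passage times by Ahlberg, Hillairet and Toropova~\cite{AHT}, and for certain crossing times in first-passage percolation in~\cite{AR,DE}. These results do not identify the threshold for the passage time. The comparison behind~\eqref{eq:idea} is in the spirit of the local analysis of the spectral sample of percolation by Garban, Pete and Schramm~\cite{GPS}.

Concentration at the scale of the standard deviation for planar rotationally invariant models is due to Basu, Sidoravicius and Sly~\cite{BSS1}, who went on to obtain a power saving for the variance~\cite{BSS2}. Armstrong and Bou-Rabee~\cite{AB} report gaps in those papers, and prove the power saving in all dimensions by another route. We therefore include a proof of the concentration that we need. It borrows record scales from~\cite{BSS1} and the volume comparison from~\cite{WA,NP}. Our chaining is close to that of~\cite{AB}, our straightness argument is Newman's~\cite{newman}, and planting goes back to van den Berg and Kesten~\cite{BK}. Barriers, and the FKG inequality off a geodesic, are familiar from~\cite{slow} and its successors. Anti-concentration by perturbing the noise is as in~\cite{cha19}.

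\subsection{Future work and outline}

The main remaining problem is to verify (H1)--(H3) on the lattice. In the plane one expects $t_v\asymp|v|^{-1/3}$. Unrefereed drafts described in~\cite{spece} propose this for the Riemannian model; we do not use them.

Sections~\ref{sec:tools} and~\ref{sec:barriers} collect Gaussian tools and static estimates. Section~\ref{sec:plane}, the only place where planarity is used, verifies the hypotheses. Section~\ref{sec:boxes} analyses nearly optimal boxes, and Section~\ref{sec:saving} proves a power saving between any two scales. Stability is proved in Section~\ref{sec:stability}, and the theorems in Section~\ref{sec:decor}.

\section{A covariance formula and other Gaussian tools}\label{sec:tools}

We write $\|\cdot\|$ for the norm of $L^2(\PP)$, $|\gamma|$ for the length of a path, and $P_t$ for the semigroup of the dynamics. In the lattice model a point off the lattice is replaced by a nearest vertex, and the resulting bounded errors are absorbed without comment.

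A {\bf cell} is an edge in the lattice model, and a unit cube of a fixed tiling in the Riemannian model. A set {\bf touches} a cell if it uses that edge, respectively comes at distance less than $1$ from that cube. Different cells carry independent noise and evolve independently. The weight of a path depends only on the cells it touches.

Since $\psi$ is bounded above and below, a geodesic from $x$ to $y$ has length at most $C|x-y|$, and spends length at most $Cr$ in any set of diameter $r\ge1$. Moreover, the cells on which $\sup|\xi|>M$ form a finitely dependent field, whose density is small for large $M$. A union bound over connected sets of cells therefore gives the following.
\begin{enumerate}
\item[(P)] For each $\vep>0$ there is $M$ such that, with probability tending to one as $\ell\to\infty$, no geodesic with endpoints in a given ball of radius $C\ell$ spends length more than $\vep\ell$ in $\{|\xi|>M\}$.
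\end{enumerate}

\begin{lemma}\label{le:cov}
The function $\cC$ is convex and decreasing, and $\cC(2t)=\Var(P_tT)$. There are functions $J_z\ge0$, indexed by cells, such that for $t\le1$
$$
|\cC'(t)|\le C\,\E O_t\le C|v|\quad\text{and}\quad|\cC'(2t)|\ge c\sum_z\|P_tJ_z\|^2.
$$
If $\pi'$ is a part of the geodesic on which $|\xi|\le M$, and $\Gamma$ contains the cells touched by $\pi'$, then almost surely $\sum_{z\in\Gamma}J_z\ge c(M)|\pi'|$.
\end{lemma}

\begin{proof}
The first sentence follows from the spectral theorem. In the Riemannian model $T$ is Lipschitz in the noise, with almost sure gradient $\nabla T(y)=\int_\pi\psi'(\xi(x))\chi(x-y)|dx|$. Also $-\cC'(t)=e^{-t}\E\langle\nabla T(\omega_0),\nabla T(\omega_t)\rangle$. All claims follow with $J_z:=\int_z\nabla T$.

In the lattice model $-\cC'(t)=e^{-t}\sum_e\textup{Inf}_e(t)$ by~\cite[Section~3]{ADS}. Here $\textup{Inf}_e(2t)=\|P^e_t(T-\E_eT)\|^2$, where $\E_e$ averages over $\omega(e)$ and $P_t^e$ acts on the other edges. By~\cite[Section~6.2]{ADS}, $\textup{Inf}_e(t)\le C\,\PP(e\in\pi_0\cap\pi_t)$ for $t\le1$. Let $J_e:=\E_e[\partial_eT]$. Bessel's inequality gives $\textup{Inf}_e(2t)\ge\|P_tJ_e\|^2$. Lowering $\omega(e)$ keeps $e$ on the geodesic, so $J_e\ge c(M)$ if $e\in\pi$ and $\omega(e)\ge-M$.
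\end{proof}

In particular,
\begin{equation}\label{eq:ES}
\E(T_0-T_t)^2\le Ct|v|.
\end{equation}

A function of the noise is increasing if it does not decrease when a non-negative function is added to $\omega$. The FKG inequality holds, by Harris' inequality and projection onto functions that are constant on small cubes. The operator $P_t$ preserves monotonicity.

Given two endpoints, order the finitely many relevant sets of cells by size, breaking ties in a fixed way. Let $\cA$ be the first set such that some geodesic touches no cell outside it. The {\bf canonical geodesic} is such a geodesic, chosen measurably from $\cA$ and $\omega|_\cA$. By minimality it touches every cell of $\cA$.

\begin{lemma}\label{le:off}
Given $\cA$ and $\omega_0|_\cA$, and for any $t\ge0$, the noise $\omega_t$ outside $\cA$ stochastically dominates unconditioned noise.
\end{lemma}

\begin{proof}
For a fixed set $A$ and fixed $\omega_0|_A$, the event $\{\cA=A\}$ is increasing in the remaining noise. Apply the FKG inequality and the monotonicity of $P_t$.
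\end{proof}

In the next lemma $|u|$ is the norm in $L^2(\RR^d)$, respectively $\ell^2$, and a subscript on $T$ indicates the noise.

\begin{lemma}\label{le:transport}
Let $E$ be an increasing event determined by a finite set $D$ of cells, with $\PP(E)\ge e^{-H}$, and let $\vep>0$. There is a random $u\ge0$, supported on $D$ and coupled with $\omega|_D$ only, with the following properties.
\begin{enumerate}[\quad (a)]
\item We have $\PP(\omega+u\in E)\ge1-\vep$ and $\E|u|^2\le2H$.
\item The law of $\omega+u$ has density at most $e^H$. For $a\in\RR$, the law of $\omega+au$ has relative entropy at most $a^2H$.
\item If $\gamma$ spends length at most $C$ in each cell, and $|\xi|\le L$ on $\gamma$ for some $L\ge1$, then
$$
|T_{\omega+au}(\gamma)-T_\omega(\gamma)|\ge c|a|\Big(T_{\omega+u}(\gamma)-T_\omega(\gamma)-C(1+|a|)^2L^2|u|^2\Big).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f$ be the conditional probability of $E$ given the averages of the noise over small cubes. (On the lattice take $f=\1_E$.) This is an increasing function of finitely many independent Gaussians. F\"ollmer's construction, see~\cite{lehec}, gives a Brownian motion $\beta$ and an adapted drift $u_s$ such that $\beta_1+\int_0^1u_s\,ds$ has density $f/\E f$. The drift is the gradient of the logarithm of a Gaussian average of $f$, so $u_s\ge0$. Its energy $\frac12\E\int|u_s|^2ds$ equals the relative entropy, which is at most $H$. For any adapted drift, the energy bounds the relative entropy of the shifted law~\cite{lehec}.

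Take $u=\int_0^1u_s\,ds$, and leave the orthogonal part of the noise unchanged. Then $\PP(\omega+u\in E)=\E f^2/\E f$, which tends to one as the cubes shrink. This proves (a) and (b).

Let $U\ge0$ be the change of $\xi$ caused by $u$. Then $\sum_z(\sup_zU)^2\le C|u|^2$. Where $(1+|a|)U\le1/L$, condition~\eqref{eq:psi} gives $|\psi(\xi+aU)-\psi(\xi)|\ge c|a|(\psi(\xi+U)-\psi(\xi))$. At most $C(1+|a|)^2L^2|u|^2$ cells contain other points, and each contributes at most $C$ to $T_{\omega+u}(\gamma)-T_\omega(\gamma)$.
\end{proof}

\section{Barriers and highways}\label{sec:barriers}

In this section we assume (H1) and (H2). Rotate coordinates so that $v=ne_1$, and write $x=(x_1,x_\perp)$. All constants are uniform in the original direction of $v$. With $\lambda:=\nabla\mu(e_1)$, hypothesis (H1) gives $\mu(x)-\lambda\cdot x\asymp|x|-x_1$. It also gives, for the {\bf defect} of a detour through $p$,
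\begin{equation}\label{eq:defect}
\mu(p-x)+\mu(y-p)-\mu(y-x)\asymp|x-p|+|p-y|-|x-y|\ge\frac{\dist(p,[x,y])^2}{|x-p|+|p-y|}.
\end{equation}

For a path from $x$ to $y$ put $\bar T(\gamma):=T(\gamma)-\lambda\cdot(y-x)$, and define $\bar T(x,y)$ accordingly. A superscript $D$ restricts the paths to the set $D$. Let
$$
w(\ell):=\sqrt{\ell\sigma(\ell)},\qquad B(z;\ell,W):=z+[-\ell,\ell]\times[-W,W]^{d-1},
$$
and $R(B):=\sup_{x,y\in B}|T(x,y)-\mu(y-x)|$. Note that $w(\ell)\le C\ell^{4/5}$.

We shall round points to grids, using the following observation. Let $x,y\in B(z;\ell,W)$ with $W\le\ell$. A displacement of at most $\vep\ell$ along $e_1$, and at most $\vep W$ in the other coordinates, has component orthogonal to $y-x$ of size at most
\begin{equation}\label{eq:round}
C\vep W\ell/|x-y|.
\end{equation}

\begin{lemma}\label{le:reg}
If $a\ge1$ and $aw(\ell)\le\ell$, then $B=B(z;\ell,aw(\ell))$ satisfies
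$$
\|R(B)\|_p\le C(p+\log a)^\alpha\sigma(\ell)\quad\text{and}\quad\PP\big(R(B)>k\sigma(\ell)\big)\le Ca\,e^{-ck^{1/\alpha}}.
$$
For $a\ge1$, the probability that some geodesic from $0$ to $ne_1$ reaches distance $aw(n)$ from $[0,ne_1]$ is at most $Ce^{-ca^{2/\alpha}}$.
\end{lemma}

\begin{proof}
For $2^i\le C\ell$, let $\Lambda_i$ be a grid in $5B$ whose mesh is $c8^{-i}/a$ times the sides of $B$. Let $X_i$ be the maximum of $|T(x,y)-\mu(y-x)|$ over $x,y\in\Lambda_i\cup\Lambda_{i+1}$ with $|x-y|\le C2^{-i}\ell$. By (H2),
$$
\|X_i\|_p\le C(p+i+\log a)^\alpha2^{-\delta i}\sigma(\ell).
$$
So it suffices to bound $R(B)$ by a multiple of $X:=\sigma(\ell)+\sum_iX_i$.

Take $x,y\in4B$. On $[x,y]$ mark the midpoint and the points approaching $x$ and $y$ dyadically. Round a marked point at distance of order $2^{-i}\ell$ from the nearer endpoint to $\Lambda_i$. By~\eqref{eq:round} it moves at most $C4^{-i}w(\ell)$ away from the segment. The resulting polygon has $\mu$-length at most $\mu(y-x)+C\sum_i8^{-i}\sigma(\ell)$, and its two last steps are bounded. Hence $T(x,y)\le\mu(y-x)+CX$.

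For $x,y\in B$, extend $[x,y]$ by its own length on both sides and round the new endpoints to grid points $x^-,y^+$. Then
$$
T(x,y)\ge T(x^-,y^+)-T(x^-,x)-T(y,y^+)\ge\mu(y-x)-CX.
$$
This proves the moment bound, and the tail bound follows.

Finally, suppose the maximal distance of a geodesic from the segment lies in $[a'w(n),2a'w(n)]$. By~\eqref{eq:defect}, $R(B(0;Cn,2a'w(n)))\ge ca'^2\sigma(n)$. Sum over dyadic $a'\ge a$.
\end{proof}

Call $\ell$ {\bf rough} if, for a fixed constant $c_0>0$,
$$
\PP\big(T(x,y)\ge\mu(y-x)+c_0\sigma(\ell)\big)\ge c_0\quad\text{whenever }|x-y|=\ell.
$$
By subadditivity $\E T(x,y)\ge\mu(y-x)$. So under (H3) all large $\ell$ are rough, by the Paley--Zygmund inequality.

Fix a small $\eta>0$. A {\bf window} at scale $\ell$ is a cube of side $w(\eta\ell)$ in a hyperplane orthogonal to $e_1$. Let $I$ and $I'$ be windows, with $I'$ between $(1-4\eta)\ell$ and $(1-3\eta)\ell$ to the right of $I$. Put $Z(I,I'):=\min_{x\in I,y\in I'}\bar T(x,y)$.

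Suppose the transversal offset of the windows is at most $\sqrt\eta\,\ell$. We can then choose $x^-$ straight behind the centre of $I$ and $y^+$ straight ahead of the centre of $I'$, at distances in $[\eta\ell,3\eta\ell]$ from them, with $|x^--y^+|=\ell$. For large $\ell$, the triangle inequality and Lemma~\ref{le:reg} give
\begin{equation}\label{eq:window}
Z(I,I')\ge T(x^-,y^+)-\mu(y^+-x^-)-Y,\qquad\|Y\|\le C\eta^\delta\sigma(\ell),
\end{equation}
where $Y:=\sup_{x\in I}\bar T(x^-,x)+\sup_{y\in I'}\bar T(y,y^+)$.

\begin{prop}\label{prop:barrier}
Let $\ell$ be rough and large, and let $D$ be a box of half-width $aw(\ell)\le\ell$, with $a\ge1$. Let $\Pi_-$ and $\Pi_+$ be hyperplanes orthogonal to $e_1$, with $\Pi_+$ at distance $L\ge C\ell$ to the right of $\Pi_-$. Set
$$
h:=c(L/\ell)\sigma(\ell)\quad\text{and}\quad H:=C(L/\ell)a^{d-1}.
$$
\begin{enumerate}[\quad (a)]
\item With probability at least $e^{-H}$, every path in $D$ from $\Pi_-$ to $\Pi_+$ has $\bar T\ge h$.
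\item Let $F_\pm\subset D\cap\Pi_\pm$, let $f_\pm(x)$ be increasing functions of the noise, and put $X:=\inf_{x\in F_-,y\in F_+}[f_-(x)+T^D(x,y)+f_+(y)]$. For every interval $S$,
$$
\PP(X\in S)\le C\frac{\sqrt H\,|S|}{h}+\PP\Big(\sup_{F_-\times F_+}\bar T^D>\frac h4\Big)+C\frac{H\log^2|D|}{h}+\frac C{|D|}.
$$
This also holds conditionally on the cells not touched by $D$.
\end{enumerate}
\end{prop}

We call the event in (a) a {\bf barrier} of height $h$ and cost $H$.

\begin{proof}
Divide the region between $\Pi_-$ and $\Pi_+$ into slabs of a thickness allowed in~\eqref{eq:window}, and tile the cross-sections of $D$ by windows. For small $\eta$, roughness and~\eqref{eq:window} give $\PP(Z(I,I')\ge c\sigma(\ell))\ge c$. If the offset is $jw(\ell)$, then~\eqref{eq:defect} and Lemma~\ref{le:reg} also bound this probability below by $1-Ce^{-j^c}$. This covers the offsets for which~\eqref{eq:window} is not available.

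By the FKG inequality, all these increasing events hold simultaneously with probability at least $e^{-H}$, since each slab has at most $Ca^{d-1}$ starting windows. Cutting a path at its first visits to the successive hyperplanes proves (a).

For (b), apply Lemma~\ref{le:transport} to the barrier, and let $0<s\le1$. Suppose that $\omega+u$ lies in the barrier, that $\sup_{F_-\times F_+}\bar T^D_\omega\le h/4$, that $|\xi|\le\log|D|$ on $D$, and that $C|u|^2\log^2|D|\le h/4$. The probability that this fails is bounded by the last three terms in (b). Applying Lemma~\ref{le:transport}(c) to a minimising path in $D$ for $\omega+su$ gives
$$
\bar T^D_{\omega+su}(x,y)\ge(1-cs)\bar T^D_\omega(x,y)+cs\cdot3h/4\ge\bar T^D_\omega(x,y)+csh/2.
$$
Hence $X(\omega+su)\ge X(\omega)+csh/2$. By Pinsker's inequality, the laws of $\omega$ and $\omega+su$ are within $s\sqrt H$ in total variation. Take $s=C|S|/h$; if this exceeds one, the claim is trivial.
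\end{proof}

Under (H3) we may take $\ell=L/k^3$. Thus, for $C\le k\le L^c$, we have:
\begin{equation}\label{eq:polybarrier}
\text{half-width at most $kw(L)$ allows a barrier with $h\ge k\sigma(L)$ and $H\le k^C$.}
\end{equation}

\begin{lemma}\label{le:highway}
Assume also \textup{(H3)}. For $M\ge1$ and $\ell=|x-y|\ge\ell_0(M)$,
$$
\PP\big(T(x,y)\le\mu(y-x)-M\sigma(\ell)\big)\ge e^{-CM^2}.
$$
\end{lemma}

\begin{proof}
Write $T=T(x,y)$. Both $E:=\{T\ge\E T+c\sigma(\ell)\}$ and $\{T\le\E T\}$ have probability at least $c$. Apply Lemma~\ref{le:transport} to $E$. With probability at least $c/2$ we have $T_\omega\le\E T$, $\omega+u\in E$, $|u|\le C$, and $|\xi|\le\log\ell$ on the geodesic $\gamma$ of $\omega$. Then $T_{\omega+u}(\gamma)-T_\omega(\gamma)\ge c\sigma(\ell)$.

By Lemma~\ref{le:transport}(c) with $a=-CM$, it follows that $T_{\omega+au}(\gamma)\le\mu(y-x)-M\sigma(\ell)$. An event with probability $c/2$ under a law of relative entropy $CM^2$ has $\PP$-probability at least $e^{-C'M^2}$.
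\end{proof}

\section{Concentration in the plane}\label{sec:plane}

\begin{prop}\label{prop:plane}
The planar Riemannian model satisfies \textup{(H1)--(H3)}.
\end{prop}

Here $\mu$ is a multiple of the Euclidean norm, so (H1) is clear. Write $T_n:=T(0,ne_1)$ and $\bar T_n:=T_n-\mu(ne_1)$. The only external input is~\cite[Theorem~1.1]{AB}, which states that $\E\exp(|\bar T_n|/(Cn^{(1-\vep)/2}))\le2$ for $n\ge1$ and some $\vep>0$. We use only the consequence $\|\bar T_n\|_p\le Cpn^{1/2}$.

Set $\alpha=50$ and $\delta=1/10$, and define
$$
s(\ell):=1\vee\sup_{p\ge1}p^{-\alpha}\|\bar T_\ell\|_p,\qquad\sigma(n):=\sup_{\ell\ge1}s(\ell)\min\big\{(n/\ell)^{1/10},(n/\ell)^{3/5}\big\}.
$$
The function $s$ is continuous and $O(\ell^{1/2})$, so the last supremum is attained. Hypothesis (H2) holds by construction, and it remains to prove (H3). Call $\ell$ a {\bf record} if $s(\ell)=\sigma(\ell)$.

\begin{lemma}\label{le:record}
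All large records are rough.
\end{lemma}

\begin{proof}
We first show that $\|\bar T_n\|_p\le Cp^{\alpha-1}\sigma(n)$ for all $n$ and $p$. Let $m=\lceil p^{20}\rceil$ and $a=p^{26}$. If $aw(n)>n/m$, then $n^{1/2}\le Cp^{46}\sigma(n)$, and the bound from~\cite{AB} suffices.

Otherwise, let $B_i$ be the part of the $i$th of $m$ equal slabs between $0$ and $ne_1$ that lies within distance $aw(n)$ of the axis. If the geodesic stays within this distance of the axis, then $|\bar T_n|\le\sum_iR(B_i)$. By Lemma~\ref{le:reg} and the Cauchy--Schwarz inequality, the opposite event contributes at most $Cp^\alpha e^{-cp^{1/25}}\sigma(n)$ to the $L^p$ norm.

The variables $R(B_i)$ have bounded range of dependence in $i$. For independent $Z_i\ge0$, Rosenthal's inequality~\cite{JSZ} gives $\|\sum Z_i\|_p\le Cp(\sum\E Z_i+(\sum\E Z_i^p)^{1/p})$. Hence
$$
\Big\|\sum_iR(B_i)\Big\|_p\le Cp\big(m\log^\alpha(2p)+p^\alpha\big)m^{-1/10}\sigma(n)\le Cp^{\alpha-1}\sigma(n).
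$$

At a large record, the supremum defining $s(n)$ is therefore attained at bounded $p$. By interpolation $\E|\bar T_n|\ge c\sigma(n)$. Since $\E\bar T_n\ge0$, also $\E(\bar T_n)_+\ge c\sigma(n)$, and the Paley--Zygmund inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:plane}]
We use three estimates. Let $D$ be a box of length $Cn$ and half-width $Cw(n)$, chosen so that with probability at least $9/10$ it contains the unit neighbourhood of the geodesic.

First, by (P) and Bessel's inequality, $\Var\,T_n\ge(\E\int_D\nabla T_n)^2/|D|\ge cn/w(n)$. It follows that
\begin{equation}\label{eq:NP}
\sigma(n)\ge cn^{1/5}.
\end{equation}

Second, let $n=K\ell$, where $K\ge K_0$ and $\ell\ge\ell_0(K)$ is a record. Apply Proposition~\ref{prop:barrier}(b) to $X=T^D(0,ne_1)$, with $h=cK\sigma(\ell)$ and $H=CKw(n)/w(\ell)$. Since $\sigma(n)\le K^{3/5}\sigma(\ell)$, we may choose $K_0$ so that $\PP(\bar T^D(0,ne_1)>h/4)\le1/5$. Then $T_n$ gives mass at most $1/2$ to every interval of length $ch/\sqrt H$. Thus, with $c$ independent of $K$,
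\begin{equation}\label{eq:WA}
\Var\,T_{K\ell}\ge c\,\sigma(\ell)^2\big(K\sigma(\ell)/\sigma(K\ell)\big)^{1/2}.
\end{equation}

Third, for $m\ge2$ and $n\ge n_0(m)$,
\begin{equation}\label{eq:slab}
\Var\,T_n\le Cm(\log m)^{2\alpha}\sigma(n/m)^2.
\end{equation}
To see this, apply the Efron--Stein inequality to the $Cm$ relevant slabs of thickness $n/m$. Resample one slab. Except with probability $Ce^{-m^c}$, both geodesics stay within distance $mw(n)$ of the axis. Let $B$ be the corresponding part of the slightly enlarged slab. Rerouting each geodesic between its first and last visits to $B$ shows that $T_n$ changes by at most the sum of the two values of $R(B)$. Lemma~\ref{le:reg} now gives~\eqref{eq:slab}.

Let $n$ be large, and let $\ell$ attain the supremum defining $\sigma(n)$. By the monotonicity properties of $\sigma$, this $\ell$ is a record, and between $\ell$ and $n$ the function $\sigma$ is an exact power. The exponent is $1/10$ if $\ell<n$, and $3/5$ if $\ell>n$. By~\eqref{eq:NP}, $\ell\to\infty$ as $n\to\infty$.

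If $n\ge K\ell$ for a large constant $K$, then~\eqref{eq:WA} gives $cK^{9/20}\le CK^{1/5}$, which is false. If $\ell\ge mn$ for a large constant $m$, then~\eqref{eq:WA} and~\eqref{eq:slab} at length $K_0\ell$ give $c\le Cm^{-1/5}(\log m)^{2\alpha}$, which is also false. So every large $n$ lies within a bounded factor of a record. Choose a record $\ell$ with $K_0\le n/\ell\le C$. Then~\eqref{eq:WA} gives (H3).
\end{proof}

\section{Nearly optimal boxes}\label{sec:boxes}

From now on we assume (H1)--(H3). Write $T=T(0,v)$, let $\pi$ be the canonical geodesic, and define the {\bf excess} of a point by
$$
\exc(z):=T(0,z)+T(z,v)-T.
$$
Let $\ell_j:=2^j$, $\sigma_j:=\sigma(\ell_j)$ and $w_j:=w(\ell_j)$. Let $\cB_j$ be a tiling of space by translates of $B(0;\ell_j,w_j)$. For $b\in\cB_j$ let $N_b:=\{\min_b\exc\le\sigma_j\}$.

\begin{prop}\label{prop:count}
For $j\ge j_0$ we have $\sum_{b\in\cB_j}\PP(N_b)\le C(1+n/\ell_j)$.
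\end{prop}

Fix $b\in\cB_j$ with centre $z_b$, and write $\ell,\sigma,w$ for $\ell_j,\sigma_j,w_j$. Fix a large number $k$, the {\bf level}, with $k^{2\alpha}w\le\ell$. For $i\ge0$ put
$$
B_i:=B(z_b;2^{i+2}\ell,2^ik^{2\alpha}w),\qquad r_i:=2^{3i/4}k\sigma.
$$
Let $\cG_i$ be the intersection of the following two events.
\begin{itemize}
\item $\cG_i^-$: every path in $B_{i+1}$, from $x$ to $y$, has weight at least $\mu(y-x)-r_i$.
\item $\cG_i^+$: all $x,y\in B_i$ are joined in $B_{i+1}$ with weight at most $\mu(y-x)+r_i$.
\end{itemize}
The first is increasing and the second decreasing. Both are determined by the set $D_i$ of cells touched by $B_{i+1}$. We write $\E_i$ for the average over the noise in $D_i$, and $\cG:=\bigcap_{i\ge0}\cG_i$.

Consider a path between points of $B_i$. If it leaves $B_{i+1}$, there is $i'>i$ such that it lies in $B_{i'+1}$ but not in $B_{i'}$. By~\eqref{eq:defect} it then has a point of defect at least $c2^{i'}k^{4\alpha}\sigma>3r_{i'}$. This proves the following.
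\begin{enumerate}
\item[($\star$)] Suppose that $\cG_{i'}^-$ holds for all $i'\ge i$. Then every path between $x,y\in B_i$ has weight at least $\mu(y-x)-r_i$. If it leaves $B_{i+1}$, its weight exceeds $\mu(y-x)+r_i$.
\end{enumerate}
So on $\bigcap_{i'\ge i}\cG_{i'}$, geodesics between points of $B_i$ stay in $B_{i+1}$, and $R(B_i)\le r_i$. Conversely, $\cG_i$ holds if $R(B_{i'+1})\le r_{i'}$ for all $i'\ge i$. Lemma~\ref{le:reg} therefore gives
$$
\PP(\cG_i^c)\le\vep_i:=C\exp\big(-(k2^i)^c\big).
$$
We let the constants in $\vep_i$ change from line to line, so that it absorbs powers of $k2^i$.

\subsection{Straightness}

\begin{lemma}\label{le:align}
Suppose that $\cG$ holds and $k\le K\le k^2$. Let $P$ be a path from $0$ to $v$, of weight at most $T+K\sigma$, through a point $z\in B_2$. Then every $q\in P$ satisfies
$$
|q_\perp-z_\perp|\le C\sqrt K\,w\,(1+|q_1-z_1|/\ell).
$$
If moreover $z\in2b$ and $0,v\notin B_i$, then $P$ first enters $B_i$ through its left face and last leaves it through its right face.
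\end{lemma}

\begin{proof}
Let $x,p,y\in B_i$ lie in this order on $P$. The defect of $p$ is at most $3r_i+K\sigma$, so $p$ is within $s_i:=C2^{7i/8}\sqrt Kw$ of $[x,y]$. Note that $s_i$ is much smaller than the sides of $B_i$.

Let $i^*\ge5$ be minimal with $0,v\in B_{i^*}$. For $i\ge i^*$, the set $P\cap B_i$ is within $s_i$ of $[0,v]$. If $i^*=5$, then points of $P\cap B_5$ after $z$ are within $s_5$ of $[z,v]$, and those before $z$ are within $s_5$ of $[0,z]$.

If $i^*>5$, then one endpoint, say $v$, lies outside $B_{i^*-1}$. As $z$ is within $s_{i^*}$ of $[0,v]$, this forces $v_1-z_1\ge c2^{i^*}\ell$. Put $p_{i^*}=v$, and for $5\le i<i^*$ let $p_i$ be the last point of $P$ in $B_i$. Then $p_i$ is within $s_{i+1}$ of $[z,p_{i+1}]$. By downward induction, $p_i$ lies on the right face of $B_i$, and the slope of $p_i-z$ is at most
$$
C\sum_{i'\ge i}\frac{s_{i'}}{2^{i'}\ell}\le C\sqrt K\,\frac w\ell.
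$$
Let $q\in P\cap B_i$ with $4\le i<i^*$. Either $q$ comes after $z$ and is near $[z,p_{i+1}]$, or it comes before $z$ and $z$ is near $[q,p_{i+1}]$. So $q$ is within $Cs_{i+1}$ of the line through $z$ and $p_{i+1}$, on the corresponding side of $z$ up to the same error.

In all cases, $|q_\perp-z_\perp|\le C2^i\sqrt Kw$ for $q\in P\cap B_i$ and $i\ge4$. If $q\in B_i\setminus B_{i-1}$ and $i\ge5$, this forces $|q_1-z_1|\ge c2^i\ell$. Both claims follow.
\end{proof}

\subsection{Irregular boxes}

Let $\nu_i:=\lceil C(i+\log k)\rceil$, with $C$ so large that $\sigma_{j+\nu_i}\ge7r_{i+2}$ and that $B_4$ meets at most $2^d$ boxes $b'\in\cB_{j+\nu_i}$. Let $N_{b,i}$ be the union of the events $N_{b'}$ over these boxes. Define also
$$
M_b:=\Big\{\min_{B_2}\exc\le\sigma\Big\},\qquad\Lambda_b:=\frac{|\pi\cap B_4|}{\ell},
$$
and
$$
\cN_b:=\big\{\E_0\1_\cG\ge9/10\big\}\cap\big\{\E_0\1_{N_b\cap\cG}>0\big\}.
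$$
The event $\cN_b$ does not depend on the noise in $D_0$. Note that $\Lambda_b\le C\1_{N_{b,1}}$.

\begin{lemma}\label{le:absorb}
There are functions $\phi_i\in[0,1]$ of the noise in $D_i$, with $\E\phi_i\le\vep_i$, such that $\Phi_b:=\sum_{i\ge1}2^i\phi_i\,\E_i\1_{N_{b,i}}$ satisfies, almost surely,
$$
\1_{M_b\setminus\cG}\le\Phi_b,\qquad\1_{N_b}\le\1_{\cN_b}+11\Phi_b.
$$
If $n\ge C\ell$, then also
\begin{equation}\label{eq:influence}
|T-\E_0T|\le Ck\sigma\,(\Lambda_b+\E_0\Lambda_b+\Phi_b).
\end{equation}
Moreover, $\PP(\cN_b)\le2\PP(N_{b,1})$.
\end{lemma}

\begin{proof}
For $i\ge0$, let $\omega^i$ be obtained from $\omega$ by resampling $D_i$, independently for different $i$. Let $F_1$ be the event that $\cG_0$ or $\cG_1$ fails in $\omega$ or $\omega^0$. For $i\ge2$, let $F_i$ be the event that $\cG_i$ fails in one of $\omega,\omega^0,\ldots,\omega^{i-1}$. Put $\phi_i:=\PP(F_i\,|\,\omega)$. It depends only on $D_i$, and given $\omega$ the event $F_i$ is independent of $\omega^i$.

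If no $F_i$ occurs, then $\cG$ holds in both $\omega$ and $\omega^0$. Otherwise let $I$ be the largest $i$ for which $F_i$ occurs. The configurations $\omega,\omega^0,\omega^I$ have the same field outside $B_{I+2}$, and all satisfy $R(B_{I+2})\le r_{I+2}$. Rerouting between first and last visits to $B_{I+2}$ shows that their passage times differ by at most $2r_{I+2}$, for all pairs of points. So if $M_b$ holds in $\omega$ or in $\omega^0$, then $N_{b,I}$ holds in $\omega^I$. Consequently
\begin{equation}\label{eq:Phi}
\E\big[2^I\,\1\{\text{some $F_i$ occurs}\}\,\1\{M_b\text{ holds in $\omega$ or $\omega^0$}\}\,\big|\,\omega\big]\le\Phi_b.
\end{equation}
Thus $\Phi_b$ bounds both $\1_{M_b\setminus\cG}$ and $\1_{M_b}\E_0\1_{\cG^c}$. This gives the first two inequalities.

If $T(\omega)\neq T(\omega^0)$, then in one of the two configurations the geodesic meets $B_2$. If some $F_i$ occurs, use~\eqref{eq:Phi}. If none does, the difference is at most $2r_2$, and by Lemma~\ref{le:align} that geodesic has length at least $\ell$ in $B_4$. This proves~\eqref{eq:influence}.

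Finally, on $\cN_b$ some choice of the noise in $D_0$ gives $N_b\cap\cG$. Every other choice that gives $\cG$ then gives $N_{b,1}$, by the same rerouting.
\end{proof}

The functions $\phi_i$ and $\E_i\1_{N_{b,i}}$ depend on disjoint sets of cells, so
$$
\|P_t(\phi_i\E_i\1_{N_{b,i}})\|\le\|\phi_i\|\,\|P_t\1_{N_{b,i}}\|.
$$
Each $b'\in\cB_{j+\nu_i}$ is associated with at most $(k2^i)^C$ boxes $b$. Hence, for $t\ge0$,
\begin{align}
\sum_{b\in\cB_j}\E\Phi_b&\le\sum_{i\ge1}\vep_i\sum_{b'\in\cB_{j+\nu_i}}\PP(N_{b'}),\label{eq:L1}\\
\sum_{b\in\cB_j}\|P_t\Phi_b\|^2&\le\sum_{i\ge1}\vep_i\sum_{b'\in\cB_{j+\nu_i}}\|P_t\1_{N_{b'}}\|^2.\label{eq:L2}
\end{align}

\subsection{Planting a fast path}

Let $\tilde\omega$ agree with $\omega$ on $D_0$ and be independent of it elsewhere. Let $\gamma$ be the canonical geodesic of $\tilde\omega$ between the points $x_\pm:=z_b\pm2\ell e_1$. Fix $C_0$ so that any point touching the cell set of a canonical geodesic is within distance $C_0$ of that geodesic.

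\begin{lemma}\label{le:plant}
For each large $k$ there are $c_2,\eta_2>0$ such that the following holds for large $j$ and $0,v\notin B_2$. Condition on a noise outside $D_0$ for which $\cN_b$ holds. Then, with probability at least $c_2$, the geodesic $\pi$ has a subpath $\rho\subset B_1$ such that
\begin{itemize}
\item $\rho$ is also a geodesic for $\tilde\omega$;
\item the endpoints of $\rho$ are within $C_0$ of $\gamma$, and at least $\eta_2\ell$ apart.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\cA$ be the cell set of $\gamma$. Let $M$ be a large constant times $k$, and let $E$ be the decreasing event that $\gamma$ has weight at most $\mu(x_+-x_-)-M\sigma$ in $\tilde\omega$. By Lemma~\ref{le:highway}, $\PP(E)\ge e^{-Ck^2}$. Consider four further conditions.
\begin{enumerate}[\quad (1)]
\item We have $\cA\subset\frac34B_0$.
\item All the events $\cG_i^+$ hold, in both $\omega$ and $\tilde\omega$.
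\item All the inequalities in the events $\cG_i^-$ hold for paths that do not touch $\cA$, in both $\omega$ and $\tilde\omega$.
\item In $\tilde\omega$, we have $T(x,y)>\mu(y-x)-\sigma$ for all $x,y\in B_0$ with $|x-y|\le\eta_2\ell$.
\end{enumerate}
By Lemma~\ref{le:reg}, (1) fails with probability at most $Ce^{-ck^4}\le\PP(E)/10$. Covering $B_0$ by boxes of length $C\eta_2\ell$ gives the same bound for (4), once $\eta_2$ is small. Given $E$, condition (2) fails with probability at most $2/10$, by the FKG inequality and the definition of $\cN_b$. Given $E$ and (1), the same holds for (3), by Lemma~\ref{le:off}. So $E$ and (1)--(4) hold together with probability at least $c_2:=\frac25e^{-Ck^2}$. We work on this event.

Choose $\omega'\in N_b\cap\cG$ that agrees with $\omega$ outside $D_0$, and write $T'$ for its passage times. It has a path through $b$ of weight at most $T'(0,v)+\sigma$. By Lemma~\ref{le:align}, this path enters and leaves $B_2$ through the end faces, within $C\sqrt kw$ of the central axis. Reroute it through $\gamma$ between these two points, using (2). This gives
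$$
T(0,v)\le T'(0,v)+Ck\sigma-M\sigma.
$$
Hence $\pi$ meets $B_2$. Let $x'$ and $y'$ be its first and last points there. Since $T'(0,v)\le T(0,v)-T(x',y')+T'(x',y')$, we obtain
$$
T(x',y')\le\mu(y'-x')+Ck\sigma-M\sigma.
$$

By (3), statement ($\star$) applies to paths that do not touch $\cA$. So $\pi$ touches $\cA$. If $x$ and $y$ are the first and last points where it does so, then
$$
T(x,y)\le\mu(y-x)+Ck\sigma-M\sigma\le\mu(y-x)-\sigma.
$$
Let $\rho$ be the part of $\pi$ between them.

In either $\omega$ or $\tilde\omega$, every geodesic between points of $B_0$ stays in $B_1$. Indeed, otherwise it would have a subpath with endpoints in $B_0$ that leaves $B_1$ without touching $\cA$, contradicting ($\star$) and (2). The two fields agree on $B_1$, so $\rho$ is a geodesic for both. Condition (4) now gives $|x-y|>\eta_2\ell$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:count}]
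Let $S_j$ be the sum in question, and fix $k$ with $11\sum_i\vep_i\le1/2$. Boundedly many $b$ have $0$ or $v$ in $B_2$. For the others, Lemma~\ref{le:plant} gives $c\ell\,\PP(\cN_b)\le\E|\pi\cap B_1|$. The boxes $B_1$ have bounded overlap, and $|\pi|\le Cn$. So Lemma~\ref{le:absorb} and~\eqref{eq:L1} yield
$$
S_j\le C(1+n/\ell_j)+11\sum_i\vep_iS_{j+\nu_i}.
$$
Since $N_b$ requires $b$ to meet the ball of radius $C(n+\sigma_j)$ about the origin, $\sup_jS_j$ is finite. Divide by $1+n/\ell_j$ and take the supremum over $j\ge j_0$.
\end{proof}

We record a consequence, valid at every level $k$ and for $\ell\le Cn$. If $\cE_b$ are events with $\E_0\1_{\cE_b}\le p$, then Lemma~\ref{le:absorb},~\eqref{eq:L1} and Proposition~\ref{prop:count} give
\begin{equation}\label{eq:palm}
\sum_{b\in\cB_j}\Big[\PP(N_b\cap\cE_b)+\PP(M_b\setminus\cG)\Big]\le C\big(k^Cp+e^{-k^c}\big)\frac n\ell.
\end{equation}
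The proof is unchanged if each cell carries the pair $(\omega_0,\omega_t)$, the events $\cG_i$ are required at both times, and the excess refers to time zero.

\section{A power saving between any two scales}\label{sec:saving}

Put $\theta(r):=\sigma(r)^2/r$, so that $t_v\asymp\theta(n)$. To sum over scales we need $\theta$ to decay polynomially from every starting scale. This does not follow from the global bound of~\cite{AB}.

\begin{prop}\label{prop:saving}
For $1\le\ell\le n$ we have $\theta(n)\le C(\ell/n)^c\theta(\ell)$. Moreover, $\E T(x,y)\ge\mu(y-x)+c\sigma(|x-y|)$ for $|x-y|\ge C$.
\end{prop}

The proof rests on the fact that the noise ahead of the geodesic can divert it.

\begin{lemma}\label{le:divert}
There is a constant $i_1$ such that, for each large $k$, there is $H$ for which the following holds for large $j$. Let $b\in\cB_j$ with $0,v\notin B_{i_1}$, let $z^0\in b$, and let $U\subset B(z^0;\ell/10,w)$ be closed. Let $\cF$ be generated by a set of cells in $\{x_1\le z^0_1+\ell/2\}$. Then
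$$
\PP\big(\cG,\ \pi\text{ meets }U\,\big|\,\cF\big)\le e^H\,\PP\Big(\tfrac12k^2\sigma\le\min_U\exc\le Ck^2\sigma\,\Big|\,\cF\Big).
$$
\end{lemma}

\begin{proof}
Let $D:=B(z^0+\frac32\ell e_1;\ell/2,C_1kw)$, with $C_1$ a large constant. Suppose that $\cG$ holds. By Lemma~\ref{le:align} with $K=k^2$, every path through $U$ of weight at most $T+k^2\sigma$ has a subpath that crosses $D$ from left to right inside $D$. This subpath has $\bar T\le C_2k^2\sigma$.

By~\eqref{eq:polybarrier}, $D$ admits a barrier of height $(C_2+2)k^2\sigma$ and cost $H=k^C$. Let $u$ be the corresponding shift from Lemma~\ref{le:transport}. If $\omega+u$ lies in the barrier, then every path through $U$ has weight more than $T+k^2\sigma$ in $\omega+u$.

Suppose also that $\pi$ passes through $z\in U$, and let $p^\pm$ be its last and first points in $B_{i_1}$. They lie on the end faces, at transversal distance at most $C2^{i_1}\sqrt kw$ from $z$. Put $q:=z+3C_1kw\,e_2$ and $q':=q+\frac12\ell e_1$. Replace the part of $\pi$ between $p^-$ and $p^+$ by geodesics along one of the routes
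$$
p^-\to q\to p^+\qquad\text{or}\qquad p^-\to z\to q'\to p^+.
$$
These geodesics stay within $C2^{i_1}\sqrt kw$ of their chords. For $i_1$ large and then $k$ large, they therefore stay at distance at least $kw$ from $D$, and are unaffected by $u$.

The first route adds at most $C(2^{-i_1}k^2+2^{i_1}k)\sigma\le k^2\sigma/2$ to the weight. The second passes through $U$ and adds at most $Ck^2\sigma$. Since $u\ge0$, the minimal excess of $U$ in $\omega+u$ lies in the stated interval. Given $\cF$, the law of $\omega+u$ has density at most $e^H$. Let $\vep\to0$ in Lemma~\ref{le:transport}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:saving}]
By (H3), the first claim follows if we prove this: for every $\vep>0$ there is $K$ such that $\Var(T)\le\vep K\sigma_j^2$ when $n=K\ell_j$ and $j$ is large.

Write $\ell=\ell_j$. Assign each cell to a box of $\cB_j$, and reveal the boxes from left to right. Let $\cF_b$ be generated by the cells of the boxes that are not further right than $b$. The martingale increment at $b$ has norm at most $\|\E[T-\E_0T\,|\,\cF_b]\|$, since all the projections involved commute. Put $\bar\Lambda_b:=\E[\Lambda_b\,|\,\cF_b]$. At a level $k_1$, estimates~\eqref{eq:influence},~\eqref{eq:L2} and Proposition~\ref{prop:count} give
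$$
\Var(T)\le Ck_1^2\sigma_j^2\Big(\sum_b\E[\bar\Lambda_b\Lambda_b]+e^{-k_1^c}K\Big).
$$
Fix $k_1$ so that the last term is small. Constants may now depend on $k_1$. We have $\Lambda_b\le C$ and $\sum_b\Lambda_b\le CK$, and it remains to show that $\sum_b\E[\bar\Lambda_b\Lambda_b]$ is a small fraction of $K$.

Take a dyadic scale $L$ with $\ell\ll L\ll n$. Let $b^L$ be the box at that scale containing $z_b$, and consider it at a level $k$. We apply Lemma~\ref{le:divert} to $b^L$, with $z^0=z_b$ and $U=B_4(b)$. Denote the event on its right-hand side by $A_{b,L}$.

The boxes $b$ with a given $b^L$ satisfy $\sum\Lambda_b\le CL/\ell$, and the sum vanishes unless $M_{b^L}$ holds. So, by~\eqref{eq:palm}, the cases where $\cG$ fails for $b^L$ contribute at most $Ce^{-k^c}K$. Those where $B_{i_1}(b^L)$ contains an endpoint contribute at most $Ck^CL/\ell$. Thus
$$
\sum_b\E[\bar\Lambda_b\Lambda_b]\le Ce^H\sum_b\E[\bar\Lambda_b\1_{A_{b,L}}]+CK\big(e^{-k^c}+k^CL/n\big).
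$$
Since $\sigma$ grows polynomially, we can choose $m$ scales $L$, with $L/\ell$ independent of $j$, for which the events $A_{b,L}$ are disjoint. Averaging over them bounds the first term by $Ce^HK/m$. Choose $k$, then $m$, and then $K$ large.

For the second claim let $r=|x-y|$. Let $T^1,\ldots,T^K$ be the passage times along $K$ consecutive translates of $[x,y]$. Let $\Delta\ge0$ be their sum minus the passage time between the two extreme points. By the FKG inequality the sum has variance at least $cK\sigma(r)^2$. By the first claim, $\|\Delta\|\ge\sigma(r)$ for a suitable constant $K$. As $\|\Delta\|_4\le C\sigma(r)$, we get $\E\Delta\ge c\sigma(r)$. Finally, subadditivity gives $\E\Delta\le K(\E T^1-\mu(y-x))$.
\end{proof}

\section{Stability of geodesics}\label{sec:stability}

Let $\pi$ and $\cA$ be the canonical geodesic and its cell set at time zero. An {\bf excursion} is a geodesic for $\omega_t$ that does not touch $\cA$, and whose endpoints $x,y$ are within $C_0$ of $\pi$. Its size is $|x-y|$. Fix a large constant $C_3$, and let $\cU_r\subset\RR$ be the union of the intervals
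$$
\big[x_1-C_3|x-y|,\ x_1+C_3|x-y|\big]
$$
over all excursions of size at least $r$. The case $t=0$ is included.

\begin{prop}\label{prop:stable}
For $r\ge1$ and $t\ge0$ we have $\E|\cU_r|\le Cn\big(r^{-c}+(t/\theta(n))^c\big)$.
\end{prop}

Consider excursions of size between $\ell/2$ and $\ell$, where $\ell=\ell_j\le Cn$. Put
$$
\zeta:=t/\theta(\ell)+1/\ell\quad\text{and}\quad k:=\zeta^{-\vep},
$$
where $\vep>0$ is a small constant, chosen last. We shall show that these excursions contribute at most $Cn\zeta^c$. By Proposition~\ref{prop:saving} the sum of these bounds over $j$ has the required form. Since $\cU_r\subset[-Cn,Cn]$, we may assume that $\zeta$ is small. In this section $\cG$ is required at both times.

\begin{lemma}\label{le:close}
There is $c_1\in(0,\delta/2]$, independent of $\vep$, with the following property. For $b\in\cB_j$, the event $\cE_b$ that $|T_0^{B_1}(x,y)-T_t^{B_1}(x,y)|>\zeta^{c_1}\sigma$ for some $x,y\in B_0$ has probability at most $C\zeta^{c_1}$.
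\end{lemma}

\begin{proof}
We may work on $\cG$, where these restricted passage times equal the unrestricted ones. Let $\eta=\zeta^{1/(100d)}$, and assume that $k^{2\alpha}\le1/\eta$. Take a grid in $B_1$ whose mesh is $\eta^3k^{-2\alpha}$ times its sides. Let $X$ be the maximum of $|T_0-T_t|$ over pairs of grid points. By~\eqref{eq:ES}, $\E X^2\le C\zeta^{9/10}\sigma^2$.

Let $R_\eta$ be the maximum of $|T(x,y)-\mu(y-x)|$, over both times and over pairs in $B_1$ at distance at most $2\eta\ell$. By Lemma~\ref{le:reg}, $R_\eta\le\eta^{\delta/2}\sigma$ except with probability $Ce^{-\eta^{-c}}$. This takes care of pairs with $|x-y|\le2\eta\ell$.

For the other pairs, follow a geodesic from $x$ to $y$ at time $t$. Let $x'$ be its first point at distance $\eta\ell$ from $x$, and $y'$ its last point at distance $\eta\ell$ from $y$. Round the midpoints of $[x,x']$ and $[y',y]$ to grid points $x^\circ$ and $y^\circ$. By~\eqref{eq:round}, their defects are at most $C\eta^3\sigma$. Hence
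$$
T_0(x,y)\le T_0(x,x^\circ)+T_t(x^\circ,y^\circ)+X+T_0(y^\circ,y)\le T_t(x,y)+X+6R_\eta+C\eta^3\sigma.
$$
The reverse bound is symmetric.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stable}]
Let $\rho$ be an excursion from $x$ to $y$ of the given size, with $x\in b\in\cB_j$. Then $N_b$ holds. By~\eqref{eq:palm} and Lemma~\ref{le:close}, the boxes for which $\cE_b$ holds or $\cG$ fails contribute at most $Cn(k^C\zeta^{c_1}+e^{-k^c})$. Assume that neither happens.

By Lemma~\ref{le:align}, $|x_\perp-y_\perp|\le C\sqrt kw$. By ($\star$) and~\eqref{eq:defect}, $\rho$ stays within $C\sqrt kw$ of $[x,y]$, and in particular inside $B_0$. For $z\in\rho$ we have $T_0(x,z)+T_0(z,y)\le T_0(x,y)+3\zeta^{c_1}\sigma$. Since $x$ and $y$ are near $\pi$,
\begin{equation}\label{eq:tie}
\exc(z)\le4\zeta^{c_1}\sigma\quad\text{for all }z\in\rho.
\end{equation}

Put $\ell':=\ell/k^4$. Fix a constant $\eta$ so small that, at scale $\ell'$, the right-hand side of the first inequality in~\eqref{eq:window} has mean at least $c\sigma(\ell')$. This is possible by Proposition~\ref{prop:saving}. Take hyperplanes orthogonal to $e_1$ with spacing $(1-3\eta)\ell'$. In each one that $\pi$ meets, let $I_i$ be the window centred at the first point of $\pi$ there.

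Group the slabs into runs of $m:=\lfloor k^4/16\rfloor$. There are at most $Cn/\ell$ relevant runs. Oriented from left to right, $\rho$ crosses a complete run of hyperplanes met by $\pi$. Let $z_i$ be its first visits to them. The part of $\rho$ between the first and the last $z_i$ has $\bar T_t\le Ck\sigma$. By Lemma~\ref{le:align}, the offsets between the windows of this run are at most $C\sqrt kw\le\sqrt\eta\,\ell'$.

{\bf Slender excursions.} Suppose that $z_i\in I_i$ throughout the run. Condition on $\cA$ and $\omega_0|_\cA$, which determines the windows. Consider the event that some path not touching $\cA$ runs through these windows in order and has $\bar T_t\le Ck\sigma$. This event is decreasing in the noise outside $\cA$. By Lemma~\ref{le:off}, its conditional probability is at most the probability, for fresh noise, that
$$
\sum_iZ(I_{i-1},I_i)\le Ck\sigma.
$$
The lower bounds~\eqref{eq:window} for these terms have bounded range of dependence and variances at most $C\sigma(\ell')^2$. Their sum has mean at least $cm\sigma(\ell')\ge ck^{8/5}\sigma$. By Chebyshev's inequality the probability is at most $C/m$. So slender excursions contribute at most $Cnk^{-4}$.

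{\bf Near ties.} Suppose instead that $z_i\notin I_i$ for some $i$. Take a dyadic scale $\ell''\asymp\ell/k^{4\alpha+8}$, and let $b''$ be the box at that scale containing $z_i$. By~\eqref{eq:tie}, $N_{b''}$ holds. In the rest of the proof $B_i$, $D_0$ and $\cG$ refer to $b''$, at level $k$. The boxes for which $\cG$ fails contribute at most $Cnk^Ce^{-k^c}$, by~\eqref{eq:palm}. So assume that $\cG$ holds.

The geodesic $\pi$ avoids $B_2$. For otherwise, Lemma~\ref{le:align} would put the centre of $I_i$ within distance $Ck^{2\alpha}w(\ell'')<w(\eta\ell')/2$ of $z_i$. Let $Y$ be the least weight at time zero of a path from $0$ to $v$ that avoids $B_2$. It does not depend on $D_0$. With $F_\pm$ the end faces of $B_0$, let
$$
X:=\inf_{p\in F_-,\,q\in F_+}\big[T_0(0,p)+T_0^{B_1}(p,q)+T_0(q,v)\big].
$$
By Lemma~\ref{le:align}, ($\star$) and~\eqref{eq:tie}, we have $Y\le X\le Y+4\zeta^{c_1}\sigma$.

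On $\cG_0^+$ we have $\sup_{F_-\times F_+}\bar T^{B_1}\le Ck^{4\alpha}\sigma(\ell'')$. By~\eqref{eq:polybarrier}, $B_1$ admits a barrier of more than four times this height and of cost $k^C$. So Proposition~\ref{prop:barrier}(b) bounds the probability that $Y\le X\le Y+4\zeta^{c_1}\sigma$, given the noise outside $D_0$, by
$$
k^C\zeta^{c_1}+Ce^{-k^c}+k^C\ell^{-\delta}\log^2\ell\le Ck^C\zeta^{c_1}.
$$
By~\eqref{eq:palm} at scale $\ell''$, near ties contribute at most $Cnk^C\zeta^{c_1}$.

The exponents of $k$ above do not depend on $\vep$. For small $\vep$, all contributions are therefore at most $Cn\zeta^c$.
\end{proof}

\section{Decorrelation of passage times}\label{sec:decor}

Fix a level $k$ so large that $\sum_i\vep_i2^{\delta\nu_i}$ is small. Constants may now depend on $k$. For a small constant $\vep_0$, let $t_j:=\vep_0\min_{i\le j}\theta(\ell_i)$. By Proposition~\ref{prop:saving}, $t_j\asymp\theta(\ell_j)$, and there is a constant $q$ with $2t_{j+q}\le t_j$ for all $j$.

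The following lemma turns nearly optimal boxes into overlap.

\begin{lemma}\label{le:overlap}
If $\vep_0$ is small and $j\ge j_0$, then every $b\in\cB_j$ with $0,v\notin B_2$ satisfies
$$
\ell_j\,\|P_{t_j}\1_{\cN_b}\|^2\le C\sum_{z\subset B_2}\|P_{t_j}J_z\|^2.
$$
\end{lemma}

\begin{proof}
Write $\ell=\ell_j$ and $t=t_j$. Let $\omega$ be obtained by running the dynamics from $\omega^*$ for time $t$. Let $(\tilde\omega^*,\tilde\omega)$ agree with $(\omega^*,\omega)$ on $D_0$, and be an independent copy of this pair elsewhere. Let $\gamma^*$ and $\gamma$ be their canonical geodesics from $x_-$ to $x_+$.

Apply Proposition~\ref{prop:stable}, with endpoints $x_\pm$, to the pairs $(\tilde\omega,\tilde\omega)$ and $(\tilde\omega^*,\tilde\omega)$. Call the resulting sets $\cU$ and $\cU^*$. Let $c_2$ and $\eta_2$ be as in Lemma~\ref{le:plant}. Choose $r$ and $M$ large and $\vep_0$ small. Then, for large $j$, the following hold except with probability $c_2/2$:
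\begin{itemize}
\item $|\cU|+|\cU^*|\le\eta_2\ell/8$;
\item no geodesic of $\tilde\omega$ in $B_1$ spends length more than $\eta_2\ell/8$ in $\{|\xi|>M\}$.
\end{itemize}
The second item uses (P). Both events are independent of $\omega$ outside $D_0$.

Suppose that they hold and that Lemma~\ref{le:plant} provides a subpath $\rho$ of $\pi$. The projection of $\rho$ on the first axis has length at least $\eta_2\ell/2$. Take $p\in\rho$ with $p_1\notin\cU\cup\cU^*$. Then $p$ lies on no excursion from $\gamma$ of size at least $r$, so it is within $Cr$ of some $p'\in\gamma$. As $C_3$ is large, $p'$ in turn lies on no excursion from $\gamma^*$ of size at least $r$. So $p$ is within $Cr$ of $\gamma^*$.

Let $\Gamma$ be the set of cells in $B_2$ within distance $Cr$ of $\gamma^*$. Then $|\Gamma|\le C\ell$. By Lemma~\ref{le:cov}, on the above event $\sum_{z\in\Gamma}J_z(\omega)\ge c\ell$. Hence
$$
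\E\Big[\sum_{z\in\Gamma}J_z(\omega)\,\Big|\,\omega|_{D_0^c}\Big]\ge c\ell\,\1_{\cN_b}(\omega).
$$
Given $\omega^*$, the set $\Gamma$ is independent of $\omega$. Conditioning on $\omega^*$ outside $D_0$ therefore gives
$$
c\ell\,P_t\1_{\cN_b}(\omega^*)\le\E\Big[\sum_{z\in\Gamma}P_tJ_z(\omega^*)\,\Big|\,\omega^*|_{D_0^c}\Big]\le C\sqrt\ell\;\E\Big[\Big(\sum_{z\subset B_2}(P_tJ_z)^2\Big)^{1/2}\,\Big|\,\omega^*|_{D_0^c}\Big].
$$
Square and take expectations.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:general}]
Let $N$ be the largest $j$ for which~\eqref{eq:influence} applies, so that $\ell_N\asymp n$. Define
$$
\cM_j:=\sigma_j^2\sum_{b\in\cB_j}\|P_{t_j}\1_{N_b}\|^2.
$$
For $j>N$, Proposition~\ref{prop:count} gives $\cM_j\le C\sigma_j^2$.

Let $j_0\le j\le N$. The Efron--Stein inequality gives $\cC(2t_j)\le\sum_b\|P_{t_j}(T-\E_0T)\|^2$. The norm $\|P_tf\|$ is decreasing in $t$, and $t_j$ is non-increasing in $j$. So~\eqref{eq:influence} and~\eqref{eq:L2} yield
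\begin{equation}\label{eq:D1}
\cC(2t_j)\le C\cM_{j+\nu_1}+C\sum_i\vep_i\cM_{j+\nu_i}.
\end{equation}
Next combine Lemmas~\ref{le:absorb},~\ref{le:overlap} and~\ref{le:cov} with~\eqref{eq:L2}. Recall that $\sigma_j^2/\ell_j\asymp t_j$, and that boundedly many boxes have $0$ or $v$ in $B_2$. We obtain
\begin{equation}\label{eq:D2}
\cM_j\le C\sigma_j^2+Ct_j|\cC'(2t_j)|+\sum_i\vep_i\cM_{j+\nu_i}.
\end{equation}
By convexity,
\begin{equation}\label{eq:D3}
t_j|\cC'(2t_j)|\le\cC(t_j)-\cC(2t_j)\le\cC(2t_{j+q})-\cC(2t_j).
\end{equation}

For $0<a\le\delta$ put
$$
S:=\sum_{j=j_0}^N2^{a(N-j)}\cM_j\quad\text{and}\quad V:=\sum_{j=j_0}^N2^{a(N-j)}\cC(2t_j).
$$
Sum~\eqref{eq:D1} and~\eqref{eq:D2} with these weights. Terms with index above $N$ contribute at most $C\sigma_N^2$, and so do the terms $\sigma_j^2$. By our choice of $k$, the last term in~\eqref{eq:D2} otherwise contributes at most $S/2$. Using~\eqref{eq:D3}, we find
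$$
V\le CS+C\sigma_N^2\quad\text{and}\quad S\le C\sigma_N^2+C(2^{aq}-1)V,
$$
with $C$ independent of $a$. For small $a$ this gives $S+V\le C\sigma_N^2$. That is,
\begin{equation}\label{eq:final}
\cC(2t_j)+\cM_j\le C2^{-a(N-j)}\sigma_N^2\quad\text{for }j_0\le j\le N.
\end{equation}

{\bf The chaotic regime.} Let $t\le1$. We may assume that $t/t_v$ is large. Let $j\ge j_0$ be minimal with $2t_j\le t$. Then $j\le N$, $t\le Ct_j$ and $t/t_v\le C2^{N-j}$. So~\eqref{eq:final} and (H3) give
$$
\Corr(T_0,T_t)\le C(t/t_v)^{-a}.
$$
A box $b\in\cB_j$ contributes at most $C\ell_j$ to $O_t$, and does so only if $N_b$ holds at both times. Hence
$$
\E O_t\le C\ell_j\cM_j/\sigma_j^2\le C(t/t_v)^{-a}\sigma_N^2/t\le Cn(t/t_v)^{-1-a}.
$$
This proves (ii).

{\bf The stable regime.} The bound on the correlation is~\eqref{eq:ES}. By (ii), there is a constant $K$ with $\cC(Kt_v)\le\Var(T)/2$. Since $|\cC'|$ is decreasing and at most $Cn$,
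$$
\tfrac12nt_v\le\cC(0)-\cC(Kt_v)\le Cnt+Kt_v|\cC'(t)|.
$$
For $t\le ct_v$ this gives $|\cC'(t)|\ge cn$, and Lemma~\ref{le:cov} yields $\E O_t\ge cn$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:plane}]
Combine Proposition~\ref{prop:plane} with Theorem~\ref{th:general}.
\end{proof}

\end{document}
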